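\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\on}{\operatorname}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bGr}{\overline{\Gr}}
\newcommand{\wGr}{\widetilde{\Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\title[Rigidity of affine Grassmannians]{Rigidity of affine Grassmannians and the reconstruction of the local field}
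\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an affine flag variety, regarded only as a perfect ind-scheme, determines the local field and the simple group from which it is built, and we find all isomorphisms between two such spaces. The same holds for the affine Grassmannian of $\SL_n$, $n\geq 3$, where one Schubert variety, and even one singular point, determines a large quotient of the ring of integers. In particular, we confirm Zhu's expectation that mixed characteristic Schubert varieties differ from the equal characteristic ones.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Isomorphisms of affine flag varieties}
\subsubsection{}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $F$ be a complete discretely valued field with residue field $k$, ring of integers $\mO$ and uniformizer $\varpi$. If $G$ is a reductive group over $F$ and $P$ is a parahoric subgroup, then $G(F)/P$ is the set of $k$-points of a perfect ind-projective ind-scheme $LG/P$. For $F=k((t))$ this is the perfection of a classical object. For $F$ of characteristic zero it was constructed by Zhu \cite{Z}, and its projectivity is due to Bhatt and Scholze \cite{BS}.

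The sheaf theory of these spaces is remarkably insensitive to $F$. For split $G$, the Satake category is always the category of representations of the dual group \cite{MV,Z}. Bando \cite{Ba} identified the derived spherical and affine Hecke categories in the two characteristics. Moreover, bounded parts of the spaces attached to close fields are isomorphic (see \cite{BI}). One is led to ask whether the spaces themselves depend on $F$. Zhu found that some small Schubert varieties for $\bQ_p$ are perfections of equal characteristic ones, and expected this to fail in general \cite[Remarks 1.15 and B.5]{Z}. We do not know of an earlier proof of this expectation. We will show that in fact the whole field $F$ can be read off from the geometry.

\subsubsection{}
Let $G$ be simply connected and absolutely almost simple over $F$, and let $P$ be a parahoric subgroup. Let $(F',G',P')$ be a second such triple, with the same residue field $k$. Suppose given
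\begin{itemize}
\item an isomorphism $\tau:F\simeq F'$ inducing on $k$ the map $c\mapsto c^{p^j}$ for some $j\in\bZ$;
\item an isomorphism $\beta:G\otimes_{F,\tau}F'\simeq G'$ taking $P$ to $P'$;
\item an element $h\in G'(F')$.
\end{itemize}
Then $gP\mapsto h\beta(\tau g)P'$ is an isomorphism $LG/P\simeq LG'/P'$ of perfect ind-schemes over $k$. We call such isomorphisms \emph{standard}.

\begin{thm}\label{main}
Let $\phi:LG/P\to LG'/P'$ be an isomorphism of ind-schemes over $k$. Then $\phi$ is standard in each of the following cases.
\begin{enumerate}
\item The parahoric $P$ is not maximal.
\item $G$ and $G'$ are both $\SL_n$, with $n\geq 3$.
\item $G$ and $G'$ are split with the same root datum, of rank at least two, the two spaces are their affine Grassmannians, and $\phi(\Gr_{\leq\mu})=\Gr'_{\leq\mu}$ for every $\mu$.
\end{enumerate}
In particular $F\simeq F'$ in these cases.
\end{thm}

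Case (1) contains the full affine flag variety of every $G$, including groups of rank one and wildly ramified groups. There is no restriction on $p$ or on the characteristics of $F$ and $F'$. So a mixed characteristic affine flag variety is not the perfection of the affine flag variety of any such group over $k((t))$.

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $E$ and $E'$ be non-archimedean local fields with residue field $\bF_q$. If the affine flag varieties of a split $G$ for $E$ and for $E'$ are isomorphic over $\bF_q$, then $E\simeq E'$. The same is true for the affine Grassmannians of $\SL_n$, $n\geq3$.
\item Let $F$ have characteristic zero. In cases (1) and (2) of Theorem \ref{main}, every homomorphism $k^\times\to\on{Aut}(LG/P)$ takes values in $G_\ad(F)$.
\end{enumerate}
\end{cor}

It is noted at the end of \cite[\S1.4]{Z} that loop rotation is absent in mixed characteristic. The second statement says that no other torus action can take its place.

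\subsection{Schubert varieties and their singularities}
\subsubsection{}
For $\GL_n$ we obtain finite dimensional statements. As in \cite{Z}, let $\bGr_N$ be the variety of sublattices of colength $N$ in $\mO^n$, and let $\wGr_N$ be its Demazure resolution. A prime marks the corresponding object for $F'$.

\begin{thm}\label{finite}
Let $n\geq 3$. The rings $\mO/\varpi^m$ and $\mO'/\varpi'^m$ are isomorphic in each of the following cases.
\begin{enumerate}
\item $\bGr_N\simeq\bGr'_N$ or $\wGr_N\simeq\wGr'_N$, and $m=\lfloor N/2\rfloor$.
\item $\Gr_{\leq\mu}\simeq\Gr'_{\leq\mu'}$ for some dominant coweights $\mu,\mu'$ of $\GL_n$, and $m=\lfloor(\mu_1-\mu_n)/4\rfloor$.
\end{enumerate}
\end{thm}

Since $\Gr_{\leq\mu}$ can be described in terms of $\mO/\varpi^{\mu_1-\mu_n}$, the exponent is optimal up to a constant factor.

Call two pointed perfect varieties \emph{smoothly equivalent} if a third one admits perfectly smooth pointed maps to both. Let $\theta=(1,0,\ldots,0,-1)$, and let $o$ be the point given by the standard lattice.

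\begin{thm}\label{local}
Let $n\geq3$ and $N\geq 1$. If $(\Gr_{\leq N\theta},o)$ and $(\Gr'_{\leq N\theta},o')$ are smoothly equivalent, then $\bGr_N\simeq\bGr'_N$. Hence $\mO/\varpi^m\simeq\mO'/\varpi'^m$ for $m=\lfloor N/2\rfloor$.
\end{thm}

Suppose that $F$ has characteristic zero and absolute ramification index $e$. Then $p\neq0$ in $\mO/\varpi^{e+1}$. So for $n\geq3$ and $N\geq 2e+2$, the varieties $\bGr_N$ and $\wGr_N$ and the singularity $(\Gr_{\leq N\theta},o)$ all differ from their counterparts for $k((t))$. For the Witt vectors this happens as soon as $N\geq4$.

\subsubsection{}
We describe the main points of the proofs. Classically, rigidity theorems for homogeneous spaces rest on lines or on vector fields \cite{Ch,De}. Perfect schemes have no vector fields, and their lines need not be intrinsic. For instance,
\[(x:y:z)\mapsto (x:y:z+x^{1/p}y^{1-1/p})\]
is an automorphism of the perfect projective plane.

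Our first step is a criterion: $\phi$ is standard as soon as it carries the translates of one Schubert variety to the translates of another, respecting their centers. The restrictions of $\phi$ to these translates form a family parametrized by the loop group. We attach regular functions to this family and show that they must be constant. It follows that $\phi$ normalizes the group action, and the theorem of Borel and Tits \cite{BoT} then supplies the field.\footnote{In rank at least two one could instead try to recover the building and use Tits' theorem \cite{T2}. This is impossible in rank one, where the building is a tree and does not determine $F$. For the relation between balls in buildings and close fields, see \cite{ST}.}

It remains to find such translates intrinsically. In case (1) they come from the cone of curves. In case (2) this cone is a single ray, and we use surfaces instead. We show that the surfaces with extremal homology class are exactly those lying in one of the obvious projective spaces of lattices. This is an analogue of Schur rigidity for complex flag manifolds (see \cite{HM}), but we prove it using the ampleness theorem of \cite{BS} and the Hodge index theorem. In case (3), and in Theorem \ref{local}, we use that certain convolution maps contract no divisor, so that they can be recovered from their targets.

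Theorem \ref{main} does not cover every maximal parahoric. In particular we do not settle the case of the affine Grassmannian of $\SL_2$. See \S\ref{open}.

\subsection{Plan of the paper}
The criterion and Theorem \ref{main}(1) are proved in \S\ref{criterion}. Surfaces in the affine Grassmannian of $\GL_n$ are studied in \S\ref{surfaces}, which contains the proofs of Theorem \ref{main}(2), Corollary \ref{cor} and Theorem \ref{finite}. In \S\ref{small} we prove Theorem \ref{main}(3) and Theorem \ref{local}.

\subsection{Notations}\label{not}
A \emph{variety} is the perfection of a separated $k$-scheme of finite type, and a \emph{point} is a $k$-point. We omit the perfection from symbols such as $\bA^n$ and $\bP^n$. Morphisms of varieties and vector bundles on them have models of finite type, and a proper bijective morphism of varieties is an isomorphism \cite[\S A.2]{Z}. Cohomology and homology have coefficients in $\bQ_\ell$, $\ell\neq p$, and Tate twists are ignored. Intersection numbers and fundamental classes are computed on models. A change of model multiplies them by a power of $p$, which will never matter.

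We write $o$ for the base point of $X=LG/P$, and use the same letter for $P$ and for its group of points. The space $X$ carries a line bundle that is ample on every closed subvariety \cite[\S\S8--9]{BS}. Its Iwahori orbits are affine spaces. Their closures are normal, because the Demazure resolutions are birational with connected fibers, so that the normalizations are bijective (see \cite[\S1.4]{Z} and \cite[\S8]{PR}). A \emph{Schubert variety} is the closure $B$ of a $P$-orbit. For $x=gP$ we put $B(x)=gB$.

We use the following standard facts about a simply connected absolutely almost simple group $G$ over $F$. It is quasi-split, so there is a homomorphism $\eta:\SL_2\to G$ with finite kernel. The group $G(F)$ is generated by the $F$-points of unipotent radicals of Borel subgroups, and its proper normal subgroups are central \cite{T1}. The parahorics are the parabolic subgroups of a Tits system in $G(F)$, and a maximal parahoric is an extension of a connected semisimple group by a pro-unipotent group \cite{BrT}.

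\section{A criterion for rigidity}\label{criterion}
In this section $(F,G,P)$ and $(F',G',P')$ are as in Theorem \ref{main}. We write $X=LG/P$ and $X'=LG'/P'$. For $c\in k^\times$, let $d(c)=\on{diag}([c],[c]^{-1})\in\SL_2(\mO)$, where $[c]$ is the Teichm\"uller lift.

\subsection{Two lemmas}
The first lemma is a counterpart of the fact that a complex loop group has no non-trivial positive energy representation of level zero (see \cite{PS}).

\begin{lem}\label{liouville}
A morphism $f:LG\to\bA^1$ that is right invariant under an open subgroup of $G(F)$ is constant on $G(F)$.
\end{lem}
\begin{proof}
The set of all such $f$ is stable under right translation. So the elements of $G(F)$ that fix all of them form a normal subgroup. It suffices to show that this subgroup contains the elements $\eta(d(c))$, since these are not all central.

Fix $f$ and $g\in G(F)$. Let $\delta=\on{diag}(\varpi^r,1)$, and consider the function
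\[f_r(\gamma)=f\big(g\,\eta(\delta\gamma\delta^{-1})\big)\]
on $L^+\SL_2$. It factors through a jet group $L^h\SL_2$. For $r\gg0$ it is right invariant under the upper unipotent matrices. It is then a function of the first column of $\gamma$, that is, a function on $L^h(\bA^2\setminus\{0\})$. This variety is the complement of a subset of codimension two in the affine space $L^h\bA^2$. So the function extends to $L^h\bA^2$. Evaluating at $([c],0)$, we see that
\[c\mapsto f_r(d(c))=f(g\,\eta(d(c)))\]
is regular at $c=0$. Taking $r\ll0$ and using the second column, we see that it is also regular at $c=\infty$. Hence it is constant.
\end{proof}

\begin{lem}\label{pic}
Let $B\subset X$ be a Schubert variety and $(T,t_0)$ a pointed connected variety. Let $\mM$ be a line bundle on $T\times B$, trivialized along $T\times\{o\}$. Then there is a unique isomorphism $\mM\simeq\pr_2^*(\mM|_{\{t_0\}\times B})$ respecting the trivializations.
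\end{lem}
\begin{proof}
Descend $\mM$ to $T_0\times B_0$, where $T_0$ is a reduced model and $B_0$ is a normal projective model. Since $B$ contains an affine space as a dense open subset, $\Pic(B_0)[1/p]$ is a finitely generated $\bZ[1/p]$-module. So the abelian variety $(\Pic^0_{B_0})_{\mathrm{red}}$ is zero, and the map from $T_0$ to the Picard scheme is constant. This gives the isomorphism. It is unique because $H^0(B,\mO_B)=k$.
\end{proof}

\subsection{Isomorphisms that respect a Schubert variety}

\begin{prop}\label{key}
Assume that $P$ and $P'$ are maximal, and let $\phi:X\to X'$ be an isomorphism over $k$. Suppose that there are Schubert varieties $B\subset X$ and $B'\subset X'$ of positive dimension such that
\begin{equation}\label{balls}
\phi(B(x))=B'(\phi(x))\quad\mbox{for all } x\in X.
\end{equation}
Then $\phi$ is standard.
\end{prop}

The proof takes the rest of this subsection. After a translation we may assume that $\phi(o)=o'$.

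Put $B_1=B$ and $B_{m+1}=\bigcup_{x\in B_m}B(x)$, and define $B'_m$ in the same way. These are Schubert varieties, being images of convolution varieties, and each pair $(B_m,B'_m)$ satisfies \eqref{balls}. The preimage of $\bigcup_m B_m$ in $G(F)$ is a submonoid. It contains $P$ and the one simple reflection that is not in $P$. So the $B_m$ exhaust $X$, and likewise the $B'_m$ exhaust $X'$.

\subsubsection{}
We first treat one $B_m$ at a time.

\begin{lem}\label{locally}
For every $g\in G(F)$ and every $m$, the automorphism $\phi g\phi^{-1}$ of $X'$ agrees on $B'_m$ with an element of $G'(F')$.
\end{lem}
\begin{proof}
We write $B,B'$ for $B_m,B'_m$. Choose congruence subgroups $K\subset P$ and $K'\subset P'$ acting trivially on $B$ and on $B'$. The group $H=P'/K'$ is connected. It has no non-trivial characters, because $P'$ is maximal. Let
\[T=\{(gK,g'K')\in LG/K\times LG'/K'\mid \phi(gP)=g'P'\}.\]
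This is an $H$-torsor over $LG/K$. It is an increasing union of connected varieties containing $t_0=(K,K')$. By \eqref{balls} there is a morphism
\[\iota:T\times B\to B',\qquad \iota_t(b)=g'^{-1}\phi(gb)\quad\mbox{for } t=(gK,g'K').\]
Each $\iota_t$ is an isomorphism sending $o$ to $o'$, and $\iota_{th}=h^{-1}\iota_t$ for $h\in H$. We have to show that every $\iota_t$ lies in $H\iota_{t_0}$.

Let $\mL'$ be a line bundle on $B'$ coming from a very ample bundle on a model, and trivialize it at $o'$. Lemma \ref{pic}, applied to the action map $H\times B'\to B'$, makes $\mL'$ equivariant under $H$; the cocycle condition follows from the uniqueness. So $H^0(B',\mL')$ is a union of finite dimensional representations of $H$. Choose one of them, say $W$, that defines an injective morphism from $B'$ to a projective space. Put $V=H^0(B,\iota_{t_0}^*\mL')$. Lemma \ref{pic}, applied to $\iota^*\mL'$, gives injective linear maps
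\[u_t=\iota_t^*:W\to V.\]
Their matrix coefficients are regular functions on $T$, and $u_{th}=u_t\circ h$. By the choice of $W$, the map $u_t$ determines $\iota_t$.

Let $\bar H\subset\GL(W)$ be the image of $H$, and let $r=\dim W$. By Chevalley's theorem, $\bar H$ is the stabilizer of a line $kw\subset\Phi(W)$, where $\Phi$ is a functor of the form
\[\Phi(-)=\wedge^a\Big(\bigoplus_{i\leq b}\on{Sym}^i\big((-)^{\oplus r}\big)\Big).\]
Indeed, one takes the top exterior power of the space of polynomials of degree $\leq b$ on $\on{End}(W)$ that vanish on $\bar H$, for $b$ large. Since $H$ has no characters, it fixes $w$, and it fixes a generator $\omega$ of $\wedge^rW$.\footnote{This is the usual proof that a subgroup without characters is observable \cite{BHM}.} Therefore the coordinates of
\[(\wedge^ru_t)(\omega)\in\wedge^rV\qquad\mbox{and}\qquad \Phi(u_t)(w)\in\Phi(V)\]
are $H$-invariant regular functions on $T$. They descend to $LG/K$, so they are constant by Lemma \ref{liouville}.

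The constancy of the first vector shows that $u_t(W)=u_{t_0}(W)$. Thus $u_t=u_{t_0}\circ\gamma$ with $\gamma\in\GL(W)$. Since $\Phi(u_{t_0})$ is injective, the constancy of the second vector gives $\gamma w=w$. So $\gamma\in\bar H$, and $\iota_t\in H\iota_{t_0}$.
\end{proof}

\subsubsection{}
Next we let $m$ grow. Fix $g$, and choose $g'$ with $\phi(gP)=g'P'$. Let $C_m$ be the set of elements of $P'$ that agree with $g'^{-1}\phi g\phi^{-1}$ on $B'_m$. By Lemma \ref{locally} it is non-empty, so it is a coset of the pointwise stabilizer of $B'_m$.

Let $K'_i$ be the congruence subgroups of $P'$. For fixed $i$, the images of the $C_m$ in $P'/K'_i$ form a decreasing sequence of non-empty closed subsets, which stabilizes. The stable images form a projective system with surjective transition maps. Take an element of its limit. It lies in $P'$, and it belongs to $C_mK'_i$ for all $m$ and $i$. As $C_mK'_i=C_m$ for $i\gg0$, it belongs to every $C_m$.

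So $\phi g\phi^{-1}$ is given on all of $X'$ by an element of $G'(F')$. The same applies to $\phi^{-1}$. The kernel of the action of $G(F)$ on $X$ is its center. Conjugation by $\phi$ is therefore an isomorphism
\[\alpha:G_\ad(F)^+\simeq G'_\ad(F')^+,\]
where $G_\ad(F)^+$ denotes the image of $G(F)$.

\subsubsection{}\label{BT}
We now use the theorem of Borel and Tits \cite[Theorem 8.1]{BoT}. Let $G_1$ and $G_2$ be adjoint absolutely simple groups over infinite fields $F_1$ and $F_2$, with $G_1$ isotropic. Then every homomorphism $G_1(F_1)^+\to G_2(F_2)$ with Zariski dense image is uniquely of the form $\beta\circ\tau$. Here $\tau:F_1\to F_2$ is a homomorphism of fields, and $\beta:G_1\otimes_\tau F_2\to G_2$ is an isogeny with $d\beta\neq0$.

Write $\alpha=\beta\circ\tau$ and $\alpha^{-1}=\beta'\circ\tau'$. The composite of $\beta'$ with the base change of $\beta$ is an $r$-fold Frobenius isogeny followed by an isogeny $\beta_0$ with $d\beta_0\neq0$, where $r=0$ in characteristic zero. By uniqueness, $\beta_0$ is the identity and $(\tau'\tau x)^{p^r}=x$ for all $x\in F$. Since $k((t))$ is not perfect, $r=0$ in all cases. So $\tau$ and $\beta$ are isomorphisms. We lift $\beta$ to the simply connected covers and obtain
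\[\phi(gP)=\beta(\tau g)P'.\]

The units of $\mO$ are the elements of $F^\times$ that have $\ell^i$-th roots for all $i$. Also $\mO=\mO^\times+\mO^\times$, and the non-zero Teichm\"uller lifts are the units that have $p^i$-th roots for all $i$. So $\tau(\mO)=\mO'$, and $\tau([c])=[\bar\tau c]$ for an automorphism $\bar\tau$ of $k$. It remains to show that $\bar\tau$ is a power of Frobenius.

Choose $x\in X$ such that the morphism $\gamma(c)=\eta(d(c))x$ from $\bG_m$ to $X$ is not constant. Define $\gamma':\bG_m\to X'$ in the same way, using $\beta\circ\eta$ and $\phi(x)$. Then $\phi\gamma(c)=\gamma'(\bar\tau c)$. So the Zariski closure $\Delta\subset\bG_m^2$ of the graph of $\bar\tau$ is a subgroup of dimension one. It is connected, as the graph is divisible. The graph has finite index in the divisible group $\Delta(k)$, hence is equal to it. Thus both projections $\Delta\to\bG_m$ are bijective, and $\bar\tau(c)=c^{\pm p^j}$ for some $j\in\bZ$. Since $\bar\tau$ is additive, the sign is positive.

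Now $(\tau,\beta)$ defines a standard isomorphism. It agrees with $\phi$ on points, so it is equal to $\phi$. This proves Proposition \ref{key}.

\subsection{Non-maximal parahorics}
We prove Theorem \ref{main}(1). We may assume that $\phi(o)=o'$. Let $\{s_j\}_{j\in J}$ be the simple reflections that are not in $P$, so that $|J|\geq2$. Let $P_j\supset P$ be the maximal parahoric not containing $s_j$, and let $\pi_j:X\to X_j=LG/P_j$ be the projection.

The closures $C_j$ of the one-dimensional Iwahori orbits give a basis of $H_2(X)$. The map $\pi_j$ contracts $C_i$ exactly when $i\neq j$. Let $C\subset X$ be a closed irreducible curve. Pairing $C$ with the pullback of an ample bundle on $X_j$, we find that the coefficient of $[C_j]$ in $[C]$ is a non-negative rational number, and that it vanishes if and only if $\pi_j$ contracts $C$. So the cone of curves is simplicial, and its facets correspond to the $\pi_j$.

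The isomorphism $\phi$ identifies the cones of curves of $X$ and $X'$. We label the facets so that they match. The fibers of $\pi_j$ are connected and projective, so $\phi$ maps them onto the fibers of $\pi'_j$. Hence $\phi$ descends to isomorphisms $\phi_j:X_j\to X'_j$.

Fix $j$, and let $i\neq j$. For $x\in X_j$ we have
\[\pi_j\pi_i^{-1}\pi_i\pi_j^{-1}(x)=B(x),\qquad\mbox{where } B=P_jP_iP_j/P_j.\]
So Proposition \ref{key} shows that $\phi_j$ is standard. Thus $\phi_j$ is equivariant for some $\beta\circ\tau$.

The stabilizer in $G(F)$ of the subvariety $P_iP_j/P_j\subset X_j$ is a proper subgroup containing $P_i$, so it is $P_i$. This means that a point $y\in X_i$ is determined by the subset $\pi_j\pi_i^{-1}(y)$ of $X_j$. Therefore every $\phi_i$ is equivariant for $\beta\circ\tau$. Since $P=\bigcap_i P_i$, so is $\phi$, and $\phi$ is standard. \qed

\section{Surfaces in the affine Grassmannian for $\GL_n$}\label{surfaces}
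In this section $n\geq3$, and $\Gr$ is the space of lattices in $F^n$. For a lattice $\La$, let $\bGr_N(\La)$ be the variety of sublattices of colength $N$. It is irreducible of dimension $N(n-1)$. Let $\bP_-(\La)=\bGr_1(\La)$, and let $\bP_+(\La)$ be the variety of lattices containing $\La$ with colength one. Both are isomorphic to $\bP^{n-1}$, and passing to dual lattices exchanges the two families.

A \emph{surface} is a closed irreducible subvariety of dimension two. We say that it is \emph{of type $-$} (resp.\ \emph{of type $+$}) if it lies in some $\bP_-(\La)$ (resp.\ $\bP_+(\La)$). No surface has both types, since $\bP_-(\La_1)\cap\bP_+(\La_2)$ is at most a line.

Each connected component $X$ of $\Gr$ has exactly two Iwahori orbits of dimension two, given by the words $s_1s_0$ and $s_{n-1}s_0$. Their closures are planes, one of each type. Their classes $e_-$ and $e_+$ form a basis of $H_4(X)$.

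\begin{prop}\label{cone}
Let $S\subset X$ be a surface, and write $[S]=a_-e_-+a_+e_+$. Then $a_\pm\in\bQ_{\geq0}$. Moreover, $a_+=0$ if and only if $S$ is of type $-$, and $a_-=0$ if and only if $S$ is of type $+$.
\end{prop}

\subsection{A second Chern class}
\subsubsection{}
Let $\wGr_N(\La)$ be the variety of chains $\La=L_0\supset L_1\supset\cdots\supset L_N$ with quotients of length one. It is a tower of $\bP^{n-1}$-bundles, and the map $\pi:\wGr_N(\La)\to\bGr_N(\La)$ is birational \cite[\S1.3]{Z}. Put
\[x_i=c_1(L_{i-1}/L_i),\qquad y_i=x_1+\cdots+x_i.\]
By \cite[\S8]{BS}, the class $y_i$ is the pullback of an ample class on $\bGr_i(\La)$.

To prove Proposition \ref{cone}, we take $\La=\varpi^{-r}\mO^n$, with $r$ so large that all lattices in $S$ and in the two planes are contained in $\varpi\La$. Let $N$ be their colength in $\La$. Then $H_4(\bGr_N(\La))=H_4(X)$.

In equal characteristic the quotients $\La/L$ form a vector bundle. This is not so in mixed characteristic, but the second Chern class survives.

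\begin{lem}\label{c2}
There is a class $c\in H^4(\bGr_N(\La))$ with $\pi^*c=\sum_{i<j}x_ix_j$.
\end{lem}
\begin{proof}
The map $\pi^*$ is injective on $H^4$, because each of the two planes is dominated by a surface in $\wGr_N(\La)$. So its image has dimension two. It suffices to show that this image consists of symmetric polynomials in the $x_i$.

Since $n\geq3$, every class in $H^4(\wGr_N(\La))$ is uniquely a quadratic polynomial $q$ in the $x_i$. Suppose that $q$ lies in the image of $\pi^*$. For $1\leq i<N$, let $D_i$ be the locus where $\varpi L_{i-1}\subset L_{i+1}$. Forgetting $L_i$ gives a $\bP^1$-bundle $D_i\to\bar D_i$. The map $\pi|_{D_i}$ factors through $\bar D_i$, so the pushforward of $q|_{D_i}$ to $\bar D_i$ is zero. Up to a non-zero scalar, this pushforward is
\[\frac{q-s_iq}{x_i-x_{i+1}},\]
where $s_i$ exchanges $x_i$ and $x_{i+1}$. This is a linear form in $x_i+x_{i+1}$ and the remaining $x_j$. These classes are linearly independent in $H^2(\bar D_i)$, since $\bar D_i$ is a tower of projective bundles and of one bundle with fiber $\Gr(2,n)$, and $n\geq3$. Hence $q=s_iq$.
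\end{proof}

\subsubsection{}
The following lemma is the main step.

\begin{lem}\label{positive}
The number $\int_Sc$ is rational and non-negative. It is zero if and only if $S$ is of type $-$.
\end{lem}
\begin{proof}
If $S\subset\bP_-(M)$, then $S$ lifts to a family of chains in which $L_1,\ldots,L_{N-1}=M$ are constant. So $\int_Sc=0$.

For the remaining assertions we may enlarge $k$. Indeed, if $S$ lies in $\bP_-(M)$ over an extension of $k$, then $M$ is the sum of any two distinct lattices in $S$. So assume that $k$ is uncountable.

Let $S^*\to S$ be a resolution of singularities, and let $L_s$ be the lattice attached to $s\in S^*$. The surface $S^*$ has only countably many irreducible curves of negative self-intersection. Fix a point $s_0$ lying on none of them. The lattice $\La_0=\bigcap_sL_s$ is strictly smaller than $L_{s_0}$. So we can choose
\[v\in L_{s_0}\setminus\La_0\quad\mbox{with}\quad \varpi v\in\La_0.\]
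Then $v\notin L_s$ for general $s$.

Choose a composition series $\La_0\subset\La_1\subset\cdots\subset\La$ with $\La_1=\La_0+\mO v$. For general $L\in S$ the length $d_i$ of $(L+\La_i)/L$ is constant, and the distinct lattices among the $L+\La_i$ form a point of $\wGr_N(\La)$. This is the only chain over $L$ that satisfies the closed conditions $\La_i\subset L_{N-d_i}$. So these chains are dense in a surface $\tilde S\subset\wGr_N(\La)$ birational to $S$.

At a general point of $\tilde S$, each quotient $L_{j-1}/L_j$ is generated by a fixed vector of $F^n$. This vector lies in $L_{j-1}$ everywhere on $\tilde S$, so it gives a non-zero section of $L_{j-1}/L_j$. Thus every $x_j$ is effective on $\tilde S$, while every $y_j$ is nef. Hence all terms are non-negative in the formula
\[\int_Sc=\sum_{j=2}^N\int_{\tilde S}x_j\,y_{j-1}.\]

Now suppose that $\int_Sc=0$, so that $x_Ny_{N-1}=0$ on $\tilde S$. Consider the rational map
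\[\psi:S^*\dashrightarrow\bGr_{N-1}(\La),\qquad s\mapsto L_s+\mO v.\]
We must show that $\psi$ is constant. Let $\Gamma\subset S^*\times\bGr_{N-1}(\La)$ be the closure of its graph. The classes $x=x_N$ and $y=y_{N-1}$ make sense on $\Gamma$, and $xy=0$ there by the projection formula. The vector $v$ is a section of $L_{N-1}/L_N$ on $\Gamma$. Its divisor $D$ has class $x$, and its support is the preimage of $\{s\mid v\in L_s\}$. Since $xy=0$, every component of $D$ is contracted in $\bGr_{N-1}(\La)$.

Away from $D$ we have $L_{N-1}=L_s+\mO v$. So a curve of $\Gamma$ that is contracted in $S^*$ lies in $D$. It would then be contracted by both projections, which is impossible. Therefore $\Gamma\to S^*$ is finite and birational, and $\Gamma=S^*$.

Assume that $\psi$ is not constant. Then $y$ is nef and not numerically trivial. As $xy=0$, the Hodge index theorem gives $x^2\leq0$. But $x+y$ is the pullback of an ample class on $S$. Hence
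\[y^2=(x+y)^2-x^2>0.\]
Every component of $D$ is orthogonal to $y$, so it has negative self-intersection, again by the Hodge index theorem. This contradicts $s_0\in D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cone}]
Lemma \ref{positive} also applies to the two planes. It shows that $c$ vanishes on $e_-$ and is positive on $e_+$. So $a_+$ is a positive rational multiple of $\int_Sc$, which gives the assertions about $a_+$. Pairing with the square of an ample class, we see that a surface of type $-$ has class in $\bQ_{>0}e_-$. By duality, the classes of the surfaces of type $+$ also lie on a single ray, which must be $\bQ_{>0}e_+$. So duality exchanges the two rays, and the assertions about $a_-$ follow.
\end{proof}

\begin{cor}\label{types}
Let each of $Z\subset\Gr$ and $Z'\subset\Gr'$ be a connected component or a Schubert variety. Assume that $Z$ contains surfaces of both types. Then an isomorphism $Z\simeq Z'$ either preserves the two types of surfaces or exchanges them.
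\end{cor}
\begin{proof}
Since $Z$ is a union of Iwahori orbits, $H_4(Z)$ embeds in $H_4(X)$. So $H_4(Z)$ has dimension two, and so has $H_4(Z')$. Thus $Z$ and $Z'$ each contain both two-dimensional orbits. By Proposition \ref{cone}, the cone generated by the classes of surfaces has two extremal rays, and the surfaces on these rays are those of the two types.
\end{proof}

\subsubsection{}
We can now complete the proofs of two statements from the introduction.

\begin{proof}[Proof of Theorem \ref{main}(2)]
By case (1) we may assume that $P$ and $P'$ are maximal. Then the two spaces are connected components of $\Gr$ and $\Gr'$. Two lattices $L_1,L_2$ in one component lie on a common surface of type $-$ or $+$ if and only if $L_1/(L_1\cap L_2)$ has length at most one. This says that their relative position is at most $\theta$. By Corollary \ref{types}, $\phi$ preserves this relation. So Proposition \ref{key} applies.
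\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the uniqueness statement in \S\ref{BT}, a standard isomorphism determines $\tau$, compatibly with composition.

For (1), extend scalars to $k=\bar\bF_q$, so that $F$ and $F'$ are the completed maximal unramified extensions of $E$ and $E'$. The isomorphism becomes standard. It commutes with the $q$-Frobenius endomorphisms, which are the standard automorphisms given by the Frobenius elements $\sigma$ of $F/E$ and $\sigma'$ of $F'/E'$. So $\tau\sigma=\sigma'\tau$, and $\tau(E)=E'$.

For (2), note that $F$ has only finitely many automorphisms over $W(k)[1/p]$. So the possible $\tau$ form an extension of a subgroup of $\bZ$ by a finite group. The outer automorphism group of $G$ is finite. Neither group has a non-trivial divisible subgroup.
\end{proof}

\subsection{Recovering the ring}
We use the fundamental theorem of projective geometry in the form proved by Ojanguren and Sridharan \cite{OS}. Let $A$ and $A'$ be commutative rings and $n\geq3$. Let $f$ be a bijection from the set of free direct summands of rank one of $A^n$ to that of $A'^n$, such that $a\subset b+c$ if and only if $f(a)\subset f(b)+f(c)$. Then $A\simeq A'$.

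\begin{prop}\label{ring}
Let $\phi:Z\to Z'$ be an isomorphism between Schubert varieties in $\Gr$ and $\Gr'$. If $Z\supset\bGr_N(\La)$ for some lattice $\La$, then $\mO/\varpi^m\simeq\mO'/\varpi'^m$ for $m=\lfloor N/2\rfloor$.
\end{prop}
\begin{proof}
We may assume that $N\geq2$. Then $\bGr_N(\La)$ contains planes of both types. For type $+$, take $M\subset\La$ of colength $N+1$ such that $\La/M$ has a three-dimensional socle, and intersect $\bP_+(M)$ with $\bGr_N(\La)$. By Corollary \ref{types}, after composing with the duality of $\Gr'$ if necessary, $\phi$ and $\phi^{-1}$ preserve types.

Let $M\subset\La$ have colength $N-i$, with $0\leq i\leq N$. We claim that there is a lattice $M'$ with
\begin{equation}\label{sub}
\phi(\bGr_i(M))=\bGr_i(M').
\end{equation}
Note that $M$ is the sum of the members of $\bGr_i(M)$. So the map $M\mapsto M'$, wherever it is defined, is injective and preserves inclusions. We prove the claim by induction on $i$, using Chow's method of adjacency \cite{Ch}.

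The case $i=0$ is trivial. Let $i=1$. Any three points of $\bP_-(M)$ lie on a plane, so their images lie in some $\bP_-(M')$. Two distinct points already determine $M'$. So $\phi$ maps $\bP_-(M)$ into a single $\bP_-(M')$, and onto it for reasons of dimension.

Let $i\geq2$, and choose distinct $M_1,M_2\in\bP_-(M)$. The lattices $M'_1$ and $M'_2$ are distinct, and both contain $(M_1\cap M_2)'$ with colength one. So $M':=M'_1+M'_2$ contains both with colength one. Let $M_3\in\bP_-(M)$. If $M_3\not\supset M_1\cap M_2$, then $M_3\cap M_1\neq M_3\cap M_2$, and therefore
\[M'_3=(M_3\cap M_1)'+(M_3\cap M_2)'\subset M'.\]
Suppose that $M_3\supset M_1\cap M_2$ and $M_3\neq M_1$. Since $n\geq3$, there is some $M_4\in\bP_-(M)$ not containing $M_1\cap M_2$. Then $M'=M'_1+M'_4$ and $M_3\not\supset M_1\cap M_4$. So the same argument gives $M'_3\subset M'$. We conclude that $\phi$ maps $\bGr_i(M)$ into $\bGr_i(M')$. Both are irreducible of the same dimension, so \eqref{sub} holds.

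The claim applies also to $\phi^{-1}$. So the partially ordered sets of sublattices of colength $\leq N$ in $\La$ and in $\La'$ are isomorphic. By duality, so are the partially ordered sets of submodules of length $\leq N$ in $(F/\mO)^n$ and in $(F'/\mO')^n$.

A submodule is cyclic if and only if its submodules form a chain. The cyclic submodules of length $m$ are the free direct summands of rank one of $(\varpi^{-m}\mO/\mO)^n$. The sum of two of them has length at most $2m\leq N$, so it is their least upper bound in our ordered set. The theorem of Ojanguren and Sridharan now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
(1) The statement for $\bGr_N$ is a case of Proposition \ref{ring}. On $\wGr_N$, the nef classes $y_1,\ldots,y_N$ form a basis of $\Pic\otimes\bQ$. For each $j$ there is a line in $\wGr_N$ along which only $L_j$ moves. So the $y_j$ generate the nef cone. Among them only $y_N$ is big, and $\bGr_N$ is the Proj of its section ring. Hence $\wGr_N\simeq\wGr'_N$ implies $\bGr_N\simeq\bGr'_N$.

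(2) Let $a$ be the mean of $\mu_1,\ldots,\mu_{n-1}$, and let $b\leq a$ be the mean of $\mu_2,\ldots,\mu_n$. Let $\nu_2\geq\cdots\geq\nu_n$ be integers with mean $b$ that differ by at most one. Put $\nu_1=\nu_2=\lceil b\rceil$ and $N=\mu_1-\lceil b\rceil$. Then $\nu+(N,0,\ldots,0)\leq\mu$, so $\Gr_{\leq\mu}$ contains $\bGr_N(\varpi^\nu\mO^n)$. In the same way, the dual of $\Gr_{\leq\mu}$ contains a translate of $\bGr_{N^*}$, where $N^*=\lfloor a\rfloor-\mu_n$. Since $N+N^*\geq\mu_1-\mu_n-1$, one of $N$ and $N^*$ is at least $\lfloor(\mu_1-\mu_n)/2\rfloor$. Now apply Proposition \ref{ring}.
\end{proof}

\section{Convolution maps that contract no divisor}\label{small}
In this section $G$ is split reductive and $\Gr$ is its affine Grassmannian. For dominant coweights $\nu$ and $\la$, consider the convolution variety
\[Y_{\nu,\la}=\{(y,x)\in\Gr\times\Gr\mid y\in\Gr_{\leq\nu},\ x\in\Gr_{\leq\la}(y)\}.\]
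It is irreducible. \'Etale locally it is the product of $\Gr_{\leq\nu}$ and $\Gr_{\leq\la}$, so it is normal.

\begin{lem}\label{nodivisor}
Assume that $\langle\alpha,\nu\rangle\langle\alpha,\la\rangle=0$ for every simple root $\alpha$, and put $\mu=\nu+\la$. Then $\pr_2:Y_{\nu,\la}\to\Gr_{\leq\mu}$ is an isomorphism over $\Gr_\mu$, and the complement of $\pr_2^{-1}(\Gr_\mu)$ has codimension at least two.
\end{lem}
\begin{proof}
We use the following consequence of the geometric Satake equivalence (\cite{MV}; \cite[Proposition 2.3, Remark 2.4]{Z}). The fiber over a point of $\Gr_\kappa$ has dimension at most $\langle\rho,\mu-\kappa\rangle$. The number of its components of this dimension that meet $\Gr_\nu\tilde\times\Gr_\la$ is the multiplicity of $V_\kappa$ in $V_\nu\otimes V_\la$.

For $\kappa=\mu$ the fiber lies in $\Gr_\nu\tilde\times\Gr_\la$, so it is a single point. This gives the first assertion. The complement of $\Gr_\nu\tilde\times\Gr_\la$ has codimension at least two. So a divisor outside $\pr_2^{-1}(\Gr_\mu)$ would force $V_{\mu-\alpha^\vee}$ to occur in $V_\nu\otimes V_\la$ for some simple root $\alpha$. By our assumption, the weight $\mu-\alpha^\vee$ has the same multiplicity in $V_\nu\otimes V_\la$ as in $V_\mu$. So this does not happen.
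\end{proof}

\subsection{Stratified isomorphisms}
We prove Theorem \ref{main}(3). Let $\la$ and $\nu$ be elements of the coroot lattice that are positive multiples of two different fundamental coweights. We fix $\la$, and take $\nu$ so large that $\dim\Gr_\nu>\dim\Gr_\la$. Put $\mu=\nu+\la$.

By Lemma \ref{nodivisor}, $\Gr_\mu$ is open in both $Y_{\nu,\la}$ and $Y_{\la,\nu}$. The first projections give maps
\[f_\nu:\Gr_\mu\to\Gr_{\leq\nu},\qquad f_\la:\Gr_\mu\to\Gr_{\leq\la}.\]
Let $\mN_\nu$ and $\mN_\la$ be the pullbacks of an ample line bundle $\mL$. By normality and the codimension bound,
\[H^0(\Gr_\mu,\mN_\nu^{\otimes r})=H^0(\Gr_{\leq\nu},\mL^{\otimes r}).\]
So $f_\nu$ is the canonical map to the Proj of the section ring of $\mN_\nu$, and $\mN_\nu$ has Iitaka dimension $\dim\Gr_\nu$. The same holds for $\la$.

In $\Gr_\mu$ the open Iwahori orbit is an affine space, and there are two orbits of codimension one. So $\Pic(\Gr_\mu)\otimes\bQ$ has dimension at most two. The classes $\mN_\nu$ and $\mN_\la$ are effective, and their Iitaka dimensions are positive, distinct and less than $\dim\Gr_\mu$. A class in the interior of the effective cone has maximal Iitaka dimension. Hence $\mN_\nu$ and $\mN_\la$ span the two boundary rays of this cone.

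It follows that $\phi^*\mN'_\nu$ is a positive rational multiple of $\mN_\nu$. So there is an isomorphism $\psi:\Gr_{\leq\nu}\to\Gr'_{\leq\nu}$ with $\psi f_\nu=f'_\nu\phi$. Since $Y_{\nu,\la}$ is the closure of the graph of $f_\nu$, the map $\psi\times\phi$ carries $Y_{\nu,\la}$ onto $Y'_{\nu,\la}$. That is,
\[\phi(\Gr_{\leq\la}(y))=\Gr'_{\leq\la}(\psi(y))\qquad\mbox{for all } y\in\Gr_{\leq\nu}.\]

As $\nu$ grows, the $\Gr_{\leq\nu}$ exhaust $\Gr$. So $\phi$ induces a bijection between the translates of $\Gr_{\leq\la}$ and those of $\Gr'_{\leq\la}$. Two points lie in a common translate if and only if their relative position is at most $\la-w_0\la$. So Proposition \ref{key} applies with $B=\Gr_{\leq\la-w_0\la}$. \qed

\subsection{Singularities}
We prove Theorem \ref{local}. So $G=\GL_n$ with $n\geq3$. Put $\La=\mO^n$ and $Z=\Gr_{\leq N\theta}$.

\subsubsection{}
Consider the following varieties of pairs of lattices, in which all inclusions have colength $N$:
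\[Y^-=\{(M,L)\mid \La\supset M\subset L\},\qquad Y^+=\{(M,L)\mid \La\subset M\supset L\}.\]
They map to $Z$ by $(M,L)\mapsto L$. Since $n\geq3$, Lemma \ref{nodivisor} applies to both maps. Both fibers over $o$ are isomorphic to $\bGr_N$.

Let $\mL$ be the determinant line bundle of \cite{BS}, and let $\mN^\pm$ be its pullback to $Y^\pm$ along $(M,L)\mapsto M$. Then $\mN^\pm$ is ample relative to $Z$. Over $\Gr_{N\theta}$ the two lattices $M$ are $\La\cap L$ and $\La+L$. The determinant of a torsion module is multiplicative in exact sequences \cite[\S5]{BS}. So the isomorphism $\La/(\La\cap L)\simeq(\La+L)/L$ gives
\begin{equation}\label{flop}
\mN^-\otimes\mN^+\simeq\mL\qquad\mbox{on }\Gr_{N\theta}.
\end{equation}

We also need that $Y^-$ is rationally smooth. It suffices to check this for $\bGr_N$. By the geometric Satake equivalence, the intersection cohomology of $\bGr_N$ has the dimension of $\on{Sym}^N(\bQ_\ell^n)$, which is the number of Iwahori orbits in $\bGr_N$. The stalks of the intersection complex satisfy parity vanishing \cite[\S2.1]{Z}. So they are all one-dimensional, as required.

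\subsubsection{}
Let $(U,u)$ be a connected pointed variety with perfectly smooth maps to $(Z,o)$ and $(Z',o')$. We are free to replace $U$ by an \'etale neighborhood of $u$. Let $(Y_i,\mN_i)$, for $i=1,2,3$, be the pullbacks to $U$ of
\[(Y^-,\mN^-),\qquad (Y^+,\mN^+),\qquad (Y'^-,\mN'^-).\]
We will show that, near $u$, the $U$-scheme $Y_3$ is isomorphic to $Y_1$ or to $Y_2$. The theorem then follows by taking the fibers over $u$.

Let $V\subset U$ be the intersection of the preimages of the two open orbits. Each $Y_i$ is normal and contains $V$, with complement of codimension at least two. By \cite{dJ} there is a perfectly smooth variety $W$, projective and generically finite over $U$, that dominates the three $Y_i$. Call a $\bQ$-divisor on $W$ \emph{exceptional} if it lies over $U\setminus V$.

We claim that there are rational numbers $a,b$, not both zero, and an exceptional divisor $E$ such that
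\begin{equation}\label{relation}
a\mN_1+b\mN_3\equiv E,
\end{equation}
where $\equiv$ denotes numerical equivalence on the fibers of $W\to U$.

Let a superscript $h$ denote the base change to the strict henselization of $U$ at $u$. By proper base change, $H^2(Y_1^h)=H^2(\bGr_N)$ is one-dimensional. Since $Y_1$ is rationally smooth and $Y_1\setminus V$ has codimension at least two, $H^2(V^h)=H^2(Y_1^h)$. So some non-trivial $\bQ_\ell$-linear combination of $c_1(\mN_1)$ and $c_1(\mN_3)$ vanishes on $V^h$. By purity, its class on $W^h$ is a $\bQ_\ell$-linear combination of classes of exceptional prime divisors. We may assume that these divisors are defined on $W$.

Taking degrees on the curves in the fiber $W_u$, we see that a system of linear equations with rational coefficients has a solution over $\bQ_\ell$ with $(a,b)\neq(0,0)$. So it has such a solution over $\bQ$. This gives \eqref{relation} on $W_u$. Numerical triviality on a fiber is an open condition on the base, so the claim follows after shrinking $U$.

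\subsubsection{}
We may assume that $\mL$ is trivial on $U$. Then \eqref{flop} shows that $\mN_1+\mN_2$ is linearly equivalent to an exceptional divisor on $W$. If $ab>0$, we use this to replace $\mN_1$ by $-\mN_2$ in \eqref{relation}. After a change of sign and of notation, we obtain in all cases
\[a\mN_i-b\mN_3\equiv E,\qquad a,b\geq0,\quad (a,b)\neq(0,0),\]
with $i\in\{1,2\}$ and $E$ exceptional.

Recall the negativity lemma (\cite[Lemma 3.39]{KM}, applied to a Stein factorization; its proof is independent of the characteristic). Let $f$ be a projective generically finite surjection of normal varieties, and let $D$ be a $\bQ$-Cartier divisor whose image has codimension at least two. If $-D$ is $f$-nef, then $D\geq0$.

On the fibers of $W\to Y_i$, the class $-E\equiv b\mN_3$ is nef. So $E\geq0$. On the fibers of $W\to Y_3$, the class $E\equiv a\mN_i$ is nef. So $E\leq0$. Hence $a\mN_i\equiv b\mN_3$. Neither line bundle is numerically trivial on $W_u$, so $a$ and $b$ are both positive.

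Consequently, a curve in a fiber of $W\to U$ is contracted in $Y_i$ if and only if it is contracted in $Y_3$. The image of $W$ in $Y_i\times_UY_3$ is therefore finite and birational over both factors. These are normal, so the image is the graph of an isomorphism. This proves the first assertion of Theorem \ref{local}. The second follows from Theorem \ref{finite}. \qed

\subsection{Remaining cases}\label{open}
We do not know whether Theorem \ref{main}(3) holds without the assumption on Schubert varieties. For the affine Grassmannian of $\SL_2$ we cannot prove the conclusion even with this assumption. There $H_4$ is one-dimensional and Lemma \ref{nodivisor} gives nothing, so we have no way to verify \eqref{balls}. We also do not know the best exponent in Theorem \ref{finite}. For the Witt vectors and $n\geq3$, the variety $\wGr_N$ is isomorphic to its equal characteristic counterpart for $N\leq2$ by \cite[Remark 1.15]{Z}, and is not for $N\geq4$. Our argument does not decide the case $N=3$.

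\end{document}
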